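# Moduli spaces of principal bundles on a curve need not be stably rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the unramified Brauer group of the moduli space of semistable $G$-bundles on a complex curve of genus $g\ge2$, for every semisimple group $G$ and every topological type. Every finite abelian group occurs. So these unirational varieties are in general not rational, and not even stably rational. We also give a single group $G$ for which stable rationality fails on the very general curve of every genus $g\geq 2$.

## 1. Introduction

Let $C$ be a smooth connected projective complex curve of genus $g\ge2$. Let $G$ be a connected semisimple complex group and put $\pi=\pi_1(G)$. The moduli space of semistable $G$-bundles on $C$ has one component $M_G^\delta(C)$ for each $\delta\in\pi$. These components are unirational [KNR, BLS]. The rationality problem asks whether they are rational, or at least stably rational.

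The unramified Brauer group $\mathrm{Br}_{nr}$ of a variety is the Brauer group of any smooth projective model. It vanishes for stably rational and for retract rational varieties.

### Previously known results

- King and Schofield proved rationality for vector bundles with fixed determinant and coprime rank and degree [KS]. Biswas and Hoffmann proved it for certain twisted symplectic bundles [BH1].
- Biswas, Hogadi and Holla proved $\mathrm{Br}_{nr}=0$ for vector bundles with any fixed determinant [BHH1], extending work of Nitsure in rank two. They also proved it for $\mathrm{PGL}_r$ [BHH2].
- Biswas and Holla computed the Brauer group of the smooth locus of $M_G^\delta(C)$ for all semisimple $G$ and $g\ge3$ [BHo]. That group is not a birational invariant.

Recent related results also point towards rationality. They include $\mathbb A^1$-connectedness theorems [DP] and the vanishing of $\mathrm{Br}_{nr}$ for quiver moduli [BPT]. To my knowledge, no $M_G^\delta(C)$ was known to be irrational.

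### New results

Let $\bar G=\prod_{i=1}^n\bar G_i$ be the adjoint group, with $\bar G_i$ simple. Let $T\subset\bar G$ be a maximal torus, $\Lambda$ its cocharacter lattice and $\Lambda_0$ the coroot lattice. Then $\pi\subset Z:=\Lambda/\Lambda_0=\pi_1(\bar G)$.

Let $(\,,)_i$ be the Weyl-invariant form on $\Lambda_{\mathbb Q}$ that is supported on the $i$-th factor and gives its short coroots square length $2$. It induces a symmetric pairing $b_i:Z\times Z\to\mathbb Q/\mathbb Z$. It therefore induces a homomorphism, also written $b_i$, on
$$\mathrm{Sym}^2\pi=(\pi\otimes\pi)/\langle u\otimes v-v\otimes u\rangle .$$
Let $k_i$ be the order of the character $b_i(\delta,\cdot)$ of $Z$. Put
$$I=\{q\in \mathrm{Sym}^2\pi:\ k_ib_i(q)=0\text{ for all }i\}.$$
Let $I'\subset I$ be the subgroup generated by those elements of $I$ that can be written as $u_1v_1+\dots+u_{2g}v_{2g}$ with $u_j,v_j\in\pi$.

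**Theorem A.** For all $C$, $G$ and $\delta$ as above,
$$\mathrm{Br}_{nr}\big(M_G^\delta(C)\big)\cong \mathrm{Hom}(I/I',\mathbb Q/\mathbb Z).$$

**Corollary B.**

1. For every $g\ge2$ and every finite abelian group $A$, there is a semisimple $G$ such that $\mathrm{Br}_{nr}(M_G^0(C))\cong A$ for every curve $C$ of genus $g$. If $A\neq0$, then $M_G^0(C)$ is neither stably rational nor retract rational.
2. If $\pi$ can be generated by $2g$ elements, then $\mathrm{Br}_{nr}(M_G^\delta(C))=0$ for all $\delta$. This applies to every almost simple group.

The groups in part 1 depend on $g$, and part 2 shows that they must. A different obstruction removes this dependence.

**Theorem C.** There are a semisimple group $G$ and $\delta\in\pi_1(G)$ such that, for every $g\ge2$ and very general $C$ of genus $g$, the variety $M_G^\delta(C)$ is not stably rational. Its unramified Brauer group is zero.

The examples are central quotients of products of special linear groups. This paper does not decide the rationality problem for almost simple groups.

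### Method

We start from the idea that Fringuelli and Viviani [FV] use for Picard groups, building on Biswas and Hoffmann [BH2]. Line bundles on the stack of $G$-bundles come from Weyl-invariant forms $b$ by transgression. They can be computed on $T$-bundles, and the centre acts on them with weight $b(\delta,\cdot)$.

We use these line bundles as *relations* among the Brauer classes coming from the fundamental group $H^1(C,\pi)$ of the stack. Ramification tests a class only on sums of $2g$ products. As in the counterexamples of Saltman and Bogomolov to Noether's problem [Sa, Bo], a class can pass all these tests without being a combination of the relations.

## 2. Brauer classes of abelian covers

Let $L/K$ be a Galois extension of function fields over $\mathbb C$ with finite abelian group $\Gamma$. Identify $\mathbb Q/\mathbb Z$ with the roots of unity. Taking commutators identifies $H^2(\Gamma,\mathbb C^*)$ with $\mathrm{Hom}(\bigwedge^2\Gamma,\mathbb Q/\mathbb Z)$. An alternating form $\omega$ thus gives a class $[\omega]\in\mathrm{Br}(K)$. The following lemma is standard; compare [Sa, Bo].

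**Lemma 2.1.**

(a) Let $v$ be a discrete valuation of $K/\mathbb C$, with inertia group $\langle\gamma\rangle$ and decomposition group $D$. Then $[\omega]$ is unramified at $v$ if and only if $\omega(\gamma\wedge\gamma')=0$ for all $\gamma'\in D$.

(b) Let $L=\mathbb C(Y)$ with $Y$ a smooth projective $\Gamma$-variety. Then $[\omega]=0$ if and only if $\omega$ is the commutator form of a line bundle on $Y$ whose isomorphism class is $\Gamma$-invariant.

*Proof.* (a) The completion of $K$ is $\kappa((t))$, with absolute Galois group $\hat{\mathbb Z}\times\mathrm{Gal}(\kappa)$. The residue is the slant product with a generator of $\hat{\mathbb Z}$, which we may choose to map to $\gamma$. The residue of $[\omega]$ is therefore the character $\pm\omega(\gamma\wedge\cdot)$ of $\mathrm{Gal}(\kappa)$. The image of $\mathrm{Gal}(\kappa)$ and $\gamma$ together generate $D$.

(b) Suppose a cocycle for $\omega$ is the coboundary of $(f_\gamma)$, with $f_\gamma\in L^*$. Then $\operatorname{div}f_\gamma$ is a $1$-cocycle in the permutation module $\operatorname{Div}Y$. So $\operatorname{div}f_\gamma=\gamma E-E$ for some divisor $E$. The $f_\gamma$ lift the elements of $\Gamma$ to $\mathcal O(\pm E)$ with commutator $\omega$. Conversely, a rational section turns such lifts into functions $f_\gamma$. ∎

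## 3. Transgression and the Brauer group of the stack

### 3.1 Models

Let $H$ be a reductive group, possibly disconnected. The holomorphic structures on a fixed smooth $H$-bundle over $C$ form an affine space. Hence the smooth stack $\mathrm{Bun}_H(C)$ has the homotopy type of $\mathrm{Map}(C,BH)$ [AB]. Homotopy and homology groups of stacks refer to this homotopy type.

A connected quasi-compact open substack has the form $[R/\mathrm{GL}_N]$ with $R$ smooth and quasi-projective. Let $U$ be the space of $N\times(N+2)$ matrices of rank $N$. We call the smooth variety $(R\times U)/\mathrm{GL}_N$ a *model* of the substack. It is open in a vector bundle over the substack, with complement of codimension $3$. It therefore has the same $\pi_1$ and $H_2$. The same construction applies to finite étale covers.

### 3.2 The stack $\mathcal M$

Let $\mathcal B=\mathrm{Bun}^\delta_{\bar G}(C)$. A $\bar G$-bundle has a class $w\in H^2(-,Z)$, the obstruction to lifting it to the simply connected cover $\tilde G$.

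The space $B\tilde G$ is $3$-connected, with $\pi_4=\mathbb Z^n$. Applying $\mathrm{Map}(C,-)$ to the fibration $B\tilde G\to B\bar G\to K(Z,2)$ gives
$$\pi_1(\mathcal B)=H^1(C,Z),\qquad 0\to\mathbb Z^n\to\pi_2(\mathcal B)\to Z\to0. \tag{1}$$
Here $\mathbb Z^n=H^2(C,\pi_4B\tilde G)$. The other two identifications are given by the Künneth components of $w$.

Put $\Gamma=H^1(C,\pi)$. Let $\mathcal M\to\mathcal B$ be the connected finite étale cover with fundamental group $\Gamma$.

**Lemma 3.1.** A dense open substack of $\mathcal M$ is a variety birational to $M_G^\delta(C)$.

*Proof.* A stable $\bar G$-bundle with a nontrivial automorphism reduces to the centralizer $H$ of a nontrivial semisimple element. There are finitely many such $H$ up to conjugacy, and $\dim\mathrm{Bun}_H=(g-1)\dim H<\dim\mathcal B$. So the stable bundles without automorphisms form a dense open substack of $\mathcal B$, which is a variety.

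Each such bundle has exactly $|H^1(C,Z/\pi)|$ lifts to $G$ up to isomorphism. All are stable of type $\delta$. This number is also the degree of $\mathcal M\to\mathcal B$. The morphism $\mathrm{Bun}^\delta_G\to\mathcal B$ lifts to $\mathcal M$, because the class $w$ of a $G$-bundle has coefficients in $\pi$. The resulting dominant rational map $M_G^\delta(C)\dashrightarrow\mathcal M$ has degree one. ∎

Let $X$ be a model of a quasi-compact open substack of $\mathcal M$ whose complement has codimension at least $3$. Such substacks exist by the Harder–Narasimhan stratification. Then $X$ is stably birational to $M_G^\delta(C)$, and $H_2(X)=H_2(\mathcal M)$.

### 3.3 The Brauer group of $X$

The cup product on $C$ defines
$$\sigma:\textstyle\bigwedge^2\Gamma\to\mathrm{Sym}^2\pi,\qquad (a\otimes u)\wedge(a'\otimes v)\mapsto(a\cdot a')\,uv,$$
where $a,a'\in H^1(C,\mathbb Z)$. In a symplectic basis, one sees that the elements $\sigma(\gamma\wedge\gamma')$ are exactly the sums of $2g$ products. Put
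$$\Theta=\{(\xi,\beta)\in\textstyle\bigwedge^2\Gamma\oplus Z:\ b_i(\sigma(\xi))=b_i(\delta,\beta)\text{ for all }i\}.$$
We need the following form of the computation in [BHo].

**Proposition 3.2.** The torsion subgroup of $H_2(\mathcal M)$ is $\Theta$, and $\mathrm{Br}(X)=\mathrm{Hom}(\Theta,\mathbb Q/\mathbb Z)$. For the $\Gamma$-cover of $X$, the class $[\omega]$ is the character $(\xi,\beta)\mapsto\omega(\xi)$.

*Proof.* Let $p_i\in H^4(B\bar G,\mathbb Q)$ be the class that restricts on $BT$ to the quadratic form $\frac12(\lambda,\lambda)_i$. Its transgression $\nu_i\in H^2(\mathcal B,\mathbb Q)$ is the integral over $C$ of $p_i$ of the universal bundle. By Grothendieck–Riemann–Roch, $\nu_i$ is a rational multiple of the first Chern class of the determinant of cohomology of the $i$-th adjoint bundle.

Define
$$\Phi=(\xi,\beta,\nu):H_2(\mathcal M)\to\textstyle\bigwedge^2\Gamma\oplus Z\oplus\mathbb Q^n .$$
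Here $\xi$ is the natural map to $H_2(\Gamma)=\bigwedge^2\Gamma$. The map $\beta$ evaluates $w$ on $\{\mathrm{pt}\}\times\mathcal M$, and $\nu=(\nu_i)$.

The generator of $\pi_4(B\bar G_i)$ comes from a long root subgroup $\mathrm{SL}_2$, on which $p_i$ is $-c_2$. So, up to sign, $\nu$ restricts to the standard inclusion on the subgroup $\mathbb Z^n$ in (1). Thus $(\beta,\nu)$ is injective on $\pi_2(\mathcal M)$. The exact sequence
$$\pi_2(\mathcal M)\to H_2(\mathcal M)\to H_2(\Gamma)\to0$$
now shows that $\Phi$ is injective and that $\ker(\xi,\beta)=\mathbb Z^n$.

We find the image of $\Phi$ using $T$-bundles. Let $x,y$ be the standard basis of $H^1(S^1\times S^1,\mathbb Z)$. Given $\gamma,\gamma'\in\Gamma$ and $\beta\in Z$, choose lifts $\tilde\gamma,\tilde\gamma'\in H^1(C,\Lambda)$. Also choose lifts $\tilde\delta\in H^2(C,\Lambda)=\Lambda$ and $\tilde\beta\in\Lambda$. Take the $T$-bundle on $C\times S^1\times S^1$ with
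$$c_1=\tilde\delta+\tilde\gamma x+\tilde\gamma'y+\tilde\beta xy .$$
It defines a class in $H_2(\mathcal M)$ with invariants $\gamma\wedge\gamma'$, $\beta$ and
$$\nu_i=\int\tfrac12(c_1,c_1)_i=(\tilde\delta,\tilde\beta)_i-\int_C(\tilde\gamma,\tilde\gamma')_i .$$
These classes and $\mathbb Z^n$ generate $H_2(\mathcal M)$. Hence
$$\operatorname{im}\Phi=\{(\xi,\beta,\nu):\ \nu_i\equiv b_i(\delta,\beta)-b_i(\sigma(\xi))\bmod\mathbb Z\}.$$
The torsion subgroup is the locus $\nu=0$, which is $\Theta$.

It also follows that the algebraic classes $\nu_i$ span $H^2(X,\mathbb Q)$. By the Kummer sequence, $\mathrm{Br}(X)$ is the quotient of $H^2(X,\mathbb Q/\mathbb Z)$ by the image of $H^2(X,\mathbb Q)$. This quotient is $\mathrm{Hom}(\Theta,\mathbb Q/\mathbb Z)$. The last assertion follows from the definition of $\xi$. ∎

## 4. Proof of Theorem A

Call an element of $\Theta$ *decomposable* if it has the form $(\gamma\wedge\gamma',\beta)$. We first realize each such element by a torus that tests ramification. For $\mathrm{PGL}_r$, this role is played in [BHH2] by Prym varieties.

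**Proposition 4.1.** Let $\theta\in\Theta$ be decomposable. There are a smooth connected variety $Y$, a loop $\ell$ in $Y$ and a morphism $f:Y\times\mathbb G_m\to\mathcal M$ with $f_*[\ell\times S^1]=\pm\theta$.

*Proof.* Write $\theta=(\gamma\wedge\gamma',\beta)$. Steps 1 and 2 are carried out in each simple factor separately. There we assume $\bar G$ simple, project all classes to that factor, and drop the index $i$.

**Step 1: a disconnected subgroup.** Let $h$ be the Coxeter number, $\alpha_1,\dots,\alpha_l$ the simple roots and $\alpha_0$ the lowest root. Define $\eta\in\Lambda_{\mathbb Q}$ by $\alpha_j(\eta)=1/h$ for $j\ge1$. Let $s\in T$ be the exponential of $\eta$, normalized so that $\Lambda$ is the kernel of the exponential. Let $H$ be the centralizer of $s$ in $\bar G$.

The identity component of $H$ is $T$. The group $H$ permutes $\alpha_0,\dots,\alpha_l$, since these are the roots with $\alpha(\eta)\equiv1/h \bmod \mathbb Z$. Taking the commutator with $s$ in $\tilde G$ gives a homomorphism
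$$\kappa:H\to Z,\qquad \kappa(a)=a\eta-\eta \bmod\Lambda_0 .$$
Its kernel is $T$, because centralizers of semisimple elements in $\tilde G$ are connected.

Let $e$ be a sum of nonzero root vectors for $\alpha_0,\dots,\alpha_l$. Kostant [Ko, §§6, 8] proved that $e$ is regular semisimple. He also proved that $s$ acts as a Coxeter element $c$ on the maximal torus $T'$ centralizing $e$. So $A=(T')^s\subset H$ has order $\det(1-c)=|Z|$. Moreover $A\cap T=1$, since an element of $T$ fixing $e$ is killed by all simple roots.

Thus $\kappa$ identifies $A$ with $Z$, and $H=T\rtimes A$. The preimage of $A$ in $\tilde G$ lies in a torus, so it is abelian.

**Step 2: an $H$-bundle on $P=C\times S^1$.** Let $y$ generate $H^1(S^1,\mathbb Z)$, and put
$$\varepsilon=\gamma-\beta y\in H^1(P,Z),\qquad v=\delta+\gamma'y\in H^2(P,Z).$$
The condition $\theta\in\Theta$ says that $\int_Pb(\varepsilon\cup v)=0$. We claim that some topological $H$-bundle on $P$ has associated $H/T$-bundle $\varepsilon$ and has $w=v$.

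View $\varepsilon$ as a flat $A$-bundle. It has $w=0$, because $H_1(P)$ is free and the preimage of $A$ in $\tilde G$ is abelian. Torsors under the $\varepsilon$-twist of $T$ are classified by $H^2(P,\Lambda_\varepsilon)$, with local coefficients. Twisting the flat bundle by such a class gives an $H$-bundle whose $w$ is that class modulo $\Lambda_0$. So we must show that the connecting homomorphism
$$\partial:H^2(P,Z)\to H^3(P,(\Lambda_0)_\varepsilon)=(\Lambda_0)_{A'}$$
kills $v$. Here $A'\subset A$ is the image of $\varepsilon$, and the identification with coinvariants is Poincaré duality.

Pairing with $\eta$ defines $\varphi:(\Lambda_0)_{A'}\to\mathbb Q/\mathbb Z$. This is well defined because $a\eta-\eta\in\Lambda$ and $(\Lambda,\Lambda_0)\subset\mathbb Z$. Under $H^2(P,Z)=H_1(P)\otimes Z$, the map $\partial$ sends $\lambda\otimes z$ to $(\varepsilon(\lambda)-1)\tilde z$, up to a global sign, where $\tilde z\in\Lambda$ lifts $z$. We have
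$$(\eta,(a-1)\tilde z)=((a^{-1}-1)\eta,\tilde z)\equiv-b(\kappa(a),z).$$
Therefore $\varphi(\partial v)=\pm\int_Pb(\varepsilon\cup v)=0$. Since $\partial v$ is torsion, it suffices to show that $\varphi$ is injective on torsion.

The lattice $\Lambda_0$ is generated by $\alpha_0^\vee,\dots,\alpha_l^\vee$, with one relation $\sum n_j\alpha_j^\vee=0$, where $n_0=1$. So $(\Lambda_0)_{A'}=F/\mathbb Zr$, where $F$ is free on the $A'$-orbits of these coroots and $r$ is the image of the relation.

Define $\psi:F\to\mathbb Q$ by $\psi(\alpha_j^\vee)=(\alpha_j^\vee,\alpha_j^\vee)/2h$. This equals $(\eta,\alpha_j^\vee)$ for $j\geq1$, and $(\eta,\alpha_0^\vee)+1$ for $j=0$. Hence $\psi$ lifts $\varphi$, and $\psi(r)=1$. A torsion element of $F/\mathbb Zr$ is represented by $qr$ with $q\in\mathbb Q$. Its image under $\varphi$ is $q\bmod\mathbb Z$. This proves the injectivity, and with it the claim.

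**Step 3: an algebraic family.** Take the product of these groups $H$, elements $s$ and bundles over all factors. The bundle on $C\times S^1$ is a loop in $\mathrm{Bun}_H(C)$. Lift it to a loop $\ell$ in a model $Y$ of an open substack. Then $C\times Y$ carries an algebraic $H$-bundle.

Let $m$ be the order of $s$. Since $s$ is central in $H$, multiplication is a homomorphism $H\times\langle s\rangle\to\bar G$. Combine our $H$-bundle with the degree $m$ Kummer cover of $\mathbb G_m$, viewed as an $\langle s\rangle$-torsor. This gives a $\bar G$-bundle on $C\times Y\times\mathbb G_m$.

Its restriction to $P\times S^1$ is the mapping torus of $s$. For a loop $\lambda$ in $P$, the obstruction class on $\lambda\times S^1$ is the commutator of $s$ with the monodromy along $\lambda$. This is $\pm\varepsilon(\lambda)$. After replacing the Kummer torsor by its inverse if necessary, we get
$$w=v+\varepsilon x=\delta+\gamma x+\gamma'y+\beta xy ,$$
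where $x$ generates $H^1(\mathbb G_m,\mathbb Z)$.

Replace $Y$ by the finite étale cover corresponding to the preimage of $\Gamma$ in $\pi_1(Y)$. Since $\gamma,\gamma'\in\Gamma$, the loop $\ell$ lifts, and the classifying morphism lifts to $f:Y\times\mathbb G_m\to\mathcal M$. The class $f_*[\ell\times S^1]$ has $(\xi,\beta)=\pm\theta$. It has $\nu=0$, because the map to $\mathcal B$ factors through $Y\times B\langle s\rangle$, where $\ell\times S^1$ is torsion. ∎

Let $\Theta'\subset\Theta$ be the subgroup generated by the decomposable elements.

**Proposition 4.2.** A class $\alpha\in\mathrm{Br}(X)=\mathrm{Hom}(\Theta,\mathbb Q/\mathbb Z)$ is unramified if and only if it vanishes on $\Theta'$.

*Proof.* Suppose $\alpha$ is unramified. Lift it to $a\in H^2(\mathcal M,\mathbb Q/\mathbb Z)$, and take $f$ as in Proposition 4.1. We may enlarge the open substack defining $X$ so that it contains the image of $f$.

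The variety $(Y\times\mathbb G_m)\times_{\mathcal M}X$ maps to $X$. The pullback of $\alpha$ to it is unramified, because $\alpha$ extends to a smooth compactification of $X$. This variety is dense and open in a vector bundle over $Y\times\mathbb G_m$. So the Brauer class of $f^*a$ is unramified, and in particular it extends to $Y\times\mathbb A^1$.

Line bundles also extend from $Y\times\mathbb G_m$ to $Y\times\mathbb A^1$. By the Kummer sequence, $f^*a$ itself extends. Since $\ell\times S^1$ bounds in $Y\times\mathbb A^1$, we get $\alpha(\theta)=0$.

Conversely, suppose $\alpha(\Theta')=0$. Then $\alpha$ kills all $(0,\beta)\in\Theta$, so it factors through the image of $\Theta$ in $\bigwedge^2\Gamma$. Extending this character gives $\alpha=[\omega]$ for some $\omega$.

The forms $k_ib_i\circ\sigma$ vanish on $\Theta$, so their Brauer classes are zero. Take a valuation with inertia generator $\gamma$, and take $\gamma'$ in its decomposition group. Lemma 2.1(a) gives $k_ib_i(\sigma(\gamma\wedge\gamma'))=0$ for all $i$.

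The character $b_i(\delta,\cdot)$ has image $\frac1{k_i}\mathbb Z/\mathbb Z$ and depends only on the $i$-th component. Hence $(\gamma\wedge\gamma',\beta)\in\Theta$ for some $\beta$. This element is decomposable, so $\omega(\gamma\wedge\gamma')=0$. By Lemma 2.1(a), $\alpha$ is unramified. ∎

**End of the proof of Theorem A.** It remains to show that $\Theta/\Theta'\cong I/I'$. By the last paragraph, the map $(\xi,\beta)\mapsto\sigma(\xi)$ sends $\Theta$ onto $I$ and $\Theta'$ onto $I'$. An element of its kernel is $(\xi,0)+(0,\beta)$ with $\sigma(\xi)=0$ and $(0,\beta)\in\Theta'$.

Let $R\subset\ker\sigma$ be generated by the elements $(a\otimes u)\wedge(a'\otimes v)$ with $a\cdot a'=0$. Since $R\oplus0\subset\Theta'$, it suffices to prove $R=\ker\sigma$.

Choose a symplectic basis $a_j,a_j'$ of $H^1(C,\mathbb Z)$. Modulo $R$, the group $\bigwedge^2\Gamma$ is generated by the elements $[u,v]_j=(a_j\otimes u)\wedge(a_j'\otimes v)$. For $j\ne k$, the orthogonal pairs $(a_j+a_k,\,a_j'-a_k')$ and $(a_j+a_k',\,a_j'+a_k)$ give
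$$[u,v]_j=[u,v]_k,\qquad [u,v]_j=[v,u]_k .$$
As $g\geq 2$, the rule $uv\mapsto[u,v]_1$ is a well-defined surjection $\mathrm{Sym}^2\pi\to\bigwedge^2\Gamma/R$. Its composite with $\sigma$ is the identity, so $R=\ker\sigma$. ∎

## 5. Proof of Corollary B

If $u_1,\dots,u_{2g}$ generate $\pi$, every element of $\mathrm{Sym}^2\pi$ has the form $\sum u_jv_j$. So $I=I'$. The fundamental group of an almost simple group needs at most two generators. This proves part 2.

For part 1, first let $A=\mathbb Z/N$ with $N\ge2$. Put $m=2g+1$ and $\pi=(\mathbb Z/N)^{2m}$. Let $x_j,y_j$ be a basis of $\pi$, and $e_j,f_j$ the dual basis of $\pi^*=\mathrm{Hom}(\pi,\mathbb Z/N)$. Elements of $\mathrm{Sym}^2\pi$ are quadratic forms on $\pi^*$. Let $S\subset\pi^*$ consist of:

- the basis vectors $e_j,f_j$;
- all sums of two distinct basis vectors, except the $e_j+f_j$;
- the vectors $e_1+f_1+e_j-f_j$ for $2\le j\le m$.

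The characters in $S$ embed $\pi$ in the centre $(\mathbb Z/N)^S$ of $\mathrm{SL}_N^S$. Put $G=\mathrm{SL}_N^S/\pi$ and $\delta=0$.

For the factor indexed by $\chi\in S$, we have $k_\chi=1$ and $b_\chi(u,v)=-\chi(u)\chi(v)/N$. So $I$ is the group of quadratic forms vanishing on $S$. Vanishing on the first two families kills all coefficients except those of the $x_jy_j$. The third family makes these coefficients equal. Thus
$$I=(\mathbb Z/N)\,Q,\qquad Q=x_1y_1+\dots+x_my_m .$$

For $a\neq0$, the polar map $\pi^*\to\pi$ of $aQ$ has image $a\pi$, which needs $4g+2$ generators. The polar map of a sum of $2g$ products has image inside a subgroup generated by $4g$ elements. Hence $I'=0$, and $\mathrm{Br}_{nr}\cong\mathbb Z/N$.

For a product $G_1\times G_2$, we have
$$I=I(G_1)\oplus\big(\pi_1(G_1)\otimes\pi_1(G_2)\big)\oplus I(G_2).$$
The middle summand lies in $I'$, and the two outer projections preserve sums of $2g$ products. So $I/I'$ is additive under products, and every $A$ occurs. ∎

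**Example.** For $g=N=2$ we get $G=\mathrm{SL}_2^{54}/(\mathbb Z/2)^{10}$. Here $M_{\mathrm{SL}_2}(C)=\mathbb P^3$, and $M_G^0(C)$ is birational to $(\mathbb P^3)^{54}/(\mathbb Z/2)^{40}$. Its irrationality can also be checked directly from Lemma 2.1.

## 6. Specialization for abelian quotients

Theorem C uses the motivic obstruction of Nicaise and Shinder [NS], which we adapt to quotients. Let $\bar K$ be the field of complex Puiseux series in $t$, with valuation ring $\bar R$. Write $\mathbb L=[\mathbb A^1]$. We use four known results.

**(V1)** [LL] Over an algebraically closed field of characteristic zero, $K_0(\mathrm{Var})/(\mathbb L)$ is the free abelian group on stable birational classes of smooth connected projective varieties.

**(V2)** (Hrushovski–Kazhdan; see [NP, §§2.5–2.6].) There is a ring homomorphism $\mathrm{Vol}$ from the Grothendieck ring of semi-algebraic sets over $\bar K$ to $K_0(\mathrm{Var}_{\mathbb C})$, with $\mathrm{Vol}(\mathbb L)=\mathbb L$. Let $\mathcal W$ be regular and of finite type over $\mathbb C[[t]]$, with reduced strict normal crossings special fibre. Then
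$$\mathrm{Vol}(\mathcal W(\bar R))=\sum(1-\mathbb L)^{\operatorname{codim}E}[E^\circ].$$
The sum is over the open strata $E^\circ$ of the special fibre, and codimension is taken in that fibre.

**(V3)** (A case of the tropical Fubini theorem [NP, §3].) Let $p:W\to\mathbb G_m^r$ be a morphism of varieties over $\mathbb C((t))$. If all fibres of $\mathrm{trop}\circ p:W(\bar K)\to\mathbb Q^r$ have the same volume, then $W$ has that volume.

**(V4)** [Be] Consider a smooth separated Deligne–Mumford stack of finite type with abelian stabilizers, in characteristic zero. After finitely many blow-ups in smooth centres and root constructions along smooth divisors, its coarse space is smooth.

**Proposition 6.1.** Let $(B,0)$ be a smooth pointed complex curve with local parameter $t$. Let $\mathcal X\to B$ be projective, and smooth with connected fibres over $B\setminus0$. Assume that $\mathcal X_0$ is reduced and that $(\mathcal X,\mathcal X_0)$ is toroidal without self-intersection. Let a finite abelian group $\Gamma$ act over $B$, preserving every stratum of $\mathcal X_0$.

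If $\mathcal X_{\bar K}/\Gamma$ is stably rational, then $Y/\Gamma$ is stably rational for some stratum $Y$.

*Proof.* Embed $\Gamma$ in a torus $\mathbb T$ of rank $r$. Suppose a split torus of rank $r'$ acts on a variety $U$ with finite stabilizers and geometric quotient $\bar U$. Piecewise, $U\to\bar U$ is a torsor under a quotient torus, hence Zariski locally trivial. So $U$ is stably birational to $\bar U$, and
$$[U]=(\mathbb L-1)^{r'}[\bar U]. \tag{2}$$
This applies to $(Y\times\mathbb T)/\Gamma\to Y/\Gamma$ for every quasi-projective $\Gamma$-variety $Y$.

*Reduction to normal crossings.* By [KKMS], a base change and a projective subdivision of the cone complex make $\mathcal X$ regular with reduced strict normal crossings fibre. The group $\Gamma$ acts trivially on the complex. It therefore acts on the new model and preserves its strata. Each new open stratum $Y'$ is a torus torsor over an old open stratum $Y$, and $\Gamma$ commutes with the torus. So $(Y'\times\mathbb T)/\Gamma$ is a torus torsor over $(Y\times\mathbb T)/\Gamma$. Hence $Y'/\Gamma$ is stably birational to $Y/\Gamma$, and we may use the new model.

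*Quotient singularities.* Let $Y$ be a smooth projective $\Gamma$-variety over $\mathbb C$ or $\bar K$. We claim that the class of $Y/\Gamma$ is congruent modulo $\mathbb L$ to that of a resolution.

Apply (V4) to the stack quotient of $Y$ by $\Gamma$. This stack is the quotient of the smooth variety $U=(Y\times\mathbb T)/\Gamma$ by a torus. Both operations in (V4) preserve the property of being such a torus quotient. A root construction does not change the coarse space. A smooth blow-up does not change $[U]$ modulo $\mathbb L$, so by (2) it does not change the class of the coarse space modulo $\mathbb L$. This proves the claim.

*The volume.* Put $\mathcal W=(\mathcal X\times\mathbb T)/\Gamma$, over $\mathbb C[[t]]$. The action of $\Gamma$ here is free, so (V2) applies to $\mathcal W$. Its open strata are the $(Y^\circ\times\mathbb T)/\Gamma$.

The projection $p:\mathcal W\to\mathbb T/\Gamma\cong\mathbb G_m^r$ is proper over $\mathbb C[[t]]$. Hence the fibre of $\mathrm{trop}\circ p$ over $0$ is $\mathcal W(\bar R)$. Translation by $\mathbb T(\bar K)$ permutes the fibres of $\mathrm{trop}\circ p$ transitively. So (V3) gives $\mathrm{Vol}(\mathcal W_{\bar K})=\mathrm{Vol}(\mathcal W(\bar R))$. By (2) and inclusion–exclusion,
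$$\mathrm{Vol}(\mathcal X_{\bar K}/\Gamma)\equiv\sum_Y[Y^\circ/\Gamma]=\sum_Y(-1)^{\operatorname{codim}Y}[Y/\Gamma]\pmod{\mathbb L},$$
where $Y$ runs over the closed strata.

If $\mathcal X_{\bar K}/\Gamma$ is stably rational, the left side is $1$ modulo $\mathbb L$, by the claim and (V1). By the same two facts, the class of a point must then occur on the right. ∎

## 7. Proof of Theorem C

We will construct a degeneration in which no stratum has a stably rational quotient.

### 7.1 The group

Let $\pi=\mathbb F_2^{130}$, with basis $x_j,y_j$ for $1\le j\le65$. Put $V=\pi^*$ and
$$Q=\sum_{j=1}^{65}x_jy_j,\qquad S=\{\chi\in V:\ x_1(\chi)=1,\ Q(\chi)=0\}.$$
The set $S$ is given by $x_1=1$ and $y_1=\sum_{j\ge2}x_jy_j$. So $|S|=|V|/4$, and $S$ spans $V$. Put
$$G=\mathrm{SL}_2^S/\pi,\qquad\delta=x_1 .$$
Every component of $\delta$ is nonzero, so every $k_\chi$ equals $2$. Thus $I=I'=\mathrm{Sym}^2\pi$, and $\mathrm{Br}_{nr}=0$ by Theorem A.

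Let $N$ be the moduli space of stable rank two bundles on $C$ with a fixed determinant of odd degree. The group $\Gamma_0=\mathrm{Jac}(C)[2]$ acts on $N$ by tensor product. Let $\Gamma=\Gamma_0\otimes\pi$ act on the factor $\chi$ of $N^S$ through the surjection $\chi:\Gamma\to\Gamma_0$. By Lemma 3.1, $M_G^\delta(C)$ is birational to $N^S/\Gamma$.

**Lemma 7.1.** Let $S'\subset S$ with $|S'|\ge|S|/3$. Let $W\subset\mathrm{Sym}^2\pi$ be spanned by the sums of four products that vanish on $S'$. Then $Q\notin W$.

*Proof.* Suppose $Q\in W$. We choose such sums $q_1,\dots,q_9$ and subspaces $V=V_0\supset V_1\supset\cdots$ with $\operatorname{codim}V_j\le8j$.

For $j\le9$ we have $\dim V_{j-1}\ge66$. So the nondegenerate polar form of $Q$ is nonzero on $V_{j-1}$. Hence one of the spanning forms, $q_j$, has nonzero polar form on $V_{j-1}$. Let $V_j\subset V_{j-1}$ be the common kernel of the eight linear forms appearing in $q_j$.

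The forms $q_1,\dots,q_{j-1}$ are constant on each coset of $V_{j-1}$. Choose a plane in $V_{j-1}$ on which the polar form of $q_j$ is nonzero. The sum of $q_j$ over any coset of this plane is $1$. So $q_j$ vanishes on at most three quarters of each coset of $V_{j-1}$.

The common zeros of $q_1,\dots,q_9$ therefore have density at most $(3/4)^9<1/12$ in $V$. They contain $S'$, which has density at least $1/12$. This is a contradiction. ∎

### 7.2 Degenerating $N$

Let $\mathcal C\to B$ be a family of genus $g$ curves with regular total space. Assume it is smooth over $B\setminus0$, and that $\mathcal C_0$ is a chain of smooth genus one curves $E_1,\dots,E_g$. Choose $B$ in the versal deformation so that its generic point is generic in $M_g$ over $\bar{\mathbb Q}$.

We freely replace $B$ by an étale neighbourhood of $0$. The relative Jacobian $\mathcal J$ is an abelian scheme, and $\Gamma_0=\mathcal J[2]=\bigoplus_jE_j[2]$. Let $e_j$ be the Weil pairing of the $j$-th summand, viewed as an $\mathbb F_2$-valued form on $\Gamma_0$.

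The degeneration below goes back to Nagaraj and Seshadri [NaS] for two components.

**Lemma 7.2.** The space $N$ extends to a family $\mathcal N\to B$ with an action of $\Gamma_0$ satisfying the hypotheses of Proposition 6.1. Its completed local rings have the form
$$\mathbb C[[t,u_1,v_1,\dots,u_s,v_s,z_1,\dots,z_k]]/(u_1v_1-t,\dots,u_sv_s-t). \tag{3}$$
Every closed stratum is smooth, projective and unirational. It carries an invariant line bundle whose commutator form is $e_1$, $e_2$ or $e_1+e_2$.

*Proof.* Fix a relative polarization. Let $\mathcal U\to B$ be the projective moduli space [Si] of semistable pure sheaves with Euler characteristic $1$ and rank two on every component. All these sheaves are stable, because the Euler characteristic is $1$.

*Local structure.* At a node, such a sheaf $F$ is either free or isomorphic to $\mathcal O\oplus\mathfrak m$. Indeed, the nodes are separating, so the stalk $\mathfrak m\oplus\mathfrak m$ would make $F$ decomposable.

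Deformations of $F$ map smoothly to those of its stalks at the nodes. The versal deformation of $\mathcal O\oplus\mathfrak m$ has equation $uv=t$ [Fa, NaS]. So $\mathcal U$ has local form (3), where $s$ is the number of non-free nodes.

*Strata.* Let $F_j$ be $F|_{E_j}$ modulo torsion. We recover $F$ from the $F_j$ by gluing. At a free node, the gluing is an isomorphism of the two fibres. At a non-free node, it is an isomorphism between one-dimensional quotients of the two fibres.

The *type* of $F$ consists of its set of non-free nodes and the degrees $d_j=\deg F_j$. By (3), the type is constant on each open stratum. By the gluing description, each nonempty type locus is irreducible. So the open strata are exactly the type loci, and $\mathcal J_0$ preserves them.

At a non-free node, we may enlarge the bundle on either side by one degree. This presents the gluing as a linear map of rank one between the two fibres. Deforming these maps to isomorphisms gives locally free deformations of $F$ with $2^s$ different multidegrees. So the $2^s$ branches of the special fibre in (3) lie on different components. Thus there is no self-intersection, and the closed strata are smooth.

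*Fixing the determinant.* Let $\mathcal P$ be the $\mathcal J$-torsor of line bundles of degree $2g-1$ with a fixed multidegree on $\mathcal C_0$. The space $\mathcal U$ has toric singularities, and the fibres of $\mathcal P$ contain no rational curves. So the determinant extends to a morphism $\det:\mathcal U\to\mathcal P$. It satisfies $\det(F\otimes L)=\det(F)\otimes L^2$. Let $\mathcal N$ be the preimage of a section of $\mathcal P$.

By equivariance, $\det$ is smooth on each stratum. We may therefore take fibre coordinates of $\mathcal P$ among the $z_i$. So $\mathcal N$ also has local form (3), with no self-intersection.

On a type locus, the fibres of $F\mapsto(\det F_j)_j$ are irreducible and unirational. This holds because bounded families of bundles with fixed determinant are dominated by spaces of extensions, and the gluing data are rational. So $\det$ is constant on these fibres. By equivariance, the two maps have the same fibres. Hence each type locus meets $\mathcal N$ in a single unirational, $\Gamma_0$-invariant stratum.

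*The line bundle.* At a general point of such a stratum $Y$, all $F_j$ are semistable. It suffices to find an equivariant rational map from $Y$ to a projective space whose commutator form is $e_1$, $e_2$ or $e_1+e_2$. Recall that a Klein four-subgroup of $\mathrm{PGL}_2$ has nonzero commutator form.

Suppose $d_j$ is even for some $j\in\{1,2\}$. The S-equivalence class of $F_j$ gives a map to $E_j/\pm1=\mathbb P^1$. The group $E_j[2]$ acts faithfully on this line, and the other summands act trivially. We obtain $e_j$.

Suppose $d_1$ and $d_2$ are odd. For $j=1,2$, the bundle $F_j$ is then the unique stable bundle $V_j$ with its determinant. It is isomorphic to $V_j\otimes L$ for every $L\in E_j[2]$. If $L\neq\mathcal O$, such an isomorphism has trace in $H^0(L)=0$, so it is nowhere scalar. Thus $E_j[2]$ acts faithfully on $\mathbb P(V_{j,p})$, where $p=E_1\cap E_2$.

If $p$ is non-free, the quotient line gives a map to $\mathbb P(V_{1,p})$, and we obtain $e_1$. If $p$ is free, the gluing gives a map to $\mathbb P\,\mathrm{Hom}(V_{1,p},V_{2,p})$, and we obtain $e_1+e_2$. ∎

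### 7.3 No stratum has a stably rational quotient

Let $\mathcal X$ be the fibre product over $B$ of copies of $\mathcal N$ indexed by $S$. Its local rings again have form (3). With its $\Gamma$-action, it satisfies the hypotheses of Proposition 6.1.

A closed stratum of $\mathcal X_0$ is a product $\prod_{\chi\in S}Y_\chi$. Write $\Gamma\cong\{\pm1\}^r$, let it act on $(\mathbb P^1)^r$ by sign changes, and put
$$Y=(\mathbb P^1)^r\times\prod_{\chi\in S}Y_\chi .$$
The action on $Y$ is faithful, and $Y/\Gamma$ is stably birational to $(\prod Y_\chi)/\Gamma$. We show that $\mathrm{Br}_{nr}(Y/\Gamma)\neq0$.

By Lemma 7.2, some $c\in\{e_1,e_2,e_1+e_2\}$ is a commutator form on $Y_\chi$ for all $\chi$ in a subset $S'$ with $|S'|\ge|S|/3$. Define
$$\sigma_c:\textstyle\bigwedge^2\Gamma\to\mathrm{Sym}^2\pi,\qquad(a\otimes u)\wedge(a'\otimes v)\mapsto c(a,a')\,uv .$$
Since $c$ has rank at most $4$, each $\sigma_c(\gamma\wedge\gamma')$ is a sum of four products. Its value at $\chi$ is $c(\chi\gamma,\chi\gamma')$.

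By Lemma 7.1, there is a homomorphism $\lambda:\mathrm{Sym}^2\pi\to\frac12\mathbb Z/\mathbb Z$ with $\lambda(W)=0$ and $\lambda(Q)\neq0$. Put $\omega=\lambda\circ\sigma_c$.

*The class $[\omega]$ is unramified.* For $\chi\in S'$, Lemma 2.1(b) gives $[\chi^*c]=0$. Let $\gamma$ generate an inertia group, and let $\gamma'$ lie in the corresponding decomposition group. Lemma 2.1(a) gives $c(\chi\gamma,\chi\gamma')=0$ for all $\chi\in S'$. So $\sigma_c(\gamma\wedge\gamma')\in W$, and $\omega(\gamma\wedge\gamma')=0$. Now apply Lemma 2.1(a) to $\omega$.

*The class $[\omega]$ is nonzero.* The factors of $Y$ are unirational, so $\operatorname{Pic}Y$ is the direct sum of their Picard groups. Line bundles on $(\mathbb P^1)^r$ are linearizable. Hence every commutator form on $Y$ has the shape $\sum_\chi\chi^*c_\chi$, with each $c_\chi$ an alternating form on $\Gamma_0$.

Choose $a,a'\in\Gamma_0$ with $c(a,a')=1$, and put
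$$\xi=\sum_{j=1}^{65}(a\otimes x_j)\wedge(a'\otimes y_j).$$
For $\chi\in S$, the image of $\xi$ in $\bigwedge^2\Gamma_0$ is $Q(\chi)\,a\wedge a'=0$. So every commutator form kills $\xi$. But $\omega(\xi)=\lambda(Q)\ne0$. By Lemma 2.1(b), $[\omega]\neq0$.

Proposition 6.1 now shows that $M_G^\delta(\mathcal C_{\bar K})$ is not stably rational.

Finally, let $C$ be any complex curve whose moduli point is generic over $\bar{\mathbb Q}$. The fields $\bar K$ and $\mathbb C$ are algebraically closed and have the same transcendence degree over $\bar{\mathbb Q}(M_g)$. So some isomorphism $\bar K\cong\mathbb C$ carries $\mathcal C_{\bar K}$ to $C$. Hence $M_G^\delta(C)$ is not stably rational. ∎
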